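\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Pair correlation for rectangular 3-tori]{A short proof of the Berry-Tabor conjecture for the pair correlation of rectangular 3-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Berry-Tabor conjecture predicts Poisson statistics for the energy levels of a typical integrable system. Kim, Marklof and Welsh confirmed this for the pair correlation of a three-dimensional box whose squared side ratios are $\kappa$-Diophantine, with $\kappa$ close to $1$. We give a short proof of their theorem and of the counting formula behind it. The proof works for all $\kappa<2$, which is the optimal range. Escape of mass is controlled by two applications of the divisor bound, and equidistribution follows from a single shearing argument. We use neither effective equidistribution, nor contraction inequalities for Margulis functions, nor Ratner's measure classification.
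\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Berry-Tabor conjecture}

According to Berry and Tabor \cite{BT}, the energy levels of a typical integrable system should behave, at the scale of their mean spacing, like independent random points. A basic test case is a particle in a box with sides $\ell_1,\ell_2,\ell_3$. Its Dirichlet eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ are the numbers
\[
Q_0(m)=x_1m_1^2+x_2m_2^2+x_3m_3^2,\qquad m\in\Z_{\geq1}^3,\qquad x_j=\pi^2/\ell_j^2 .
\]
Let $V=\ell_1\ell_2\ell_3/(6\pi^2)$ be the volume of $\{w\in\R_{>0}^3:Q_0(w)<1\}$. The unfolded levels $E_j=V\lambda_j^{3/2}$ have mean spacing one, and we put
\[
\cR_T(A)=\#\{(i,j): i\neq j,\ E_i<T,\ E_j-E_i\in A\}.
\]
Write $\|\cdot\|$ for the distance to the nearest integer. For $\kappa\geq 1$, a real number $y$ is \emph{$\kappa$-Diophantine} if $\|qy\|\gg q^{-\kappa}$ for all integers $q\geq1$.

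\begin{thm}\label{thm:main}
Suppose that the ratios $x_i/x_j$, $i\neq j$, are $\kappa$-Diophantine for some $\kappa<2$. Then
\[
\lim_{T\to\infty}\frac{\cR_T(A)}{T}=|A|
\]
for every bounded Borel set $A\subset\R$ with $|\partial A|=0$.
\end{thm}

For $\kappa$ sufficiently close to $1$ this is the main theorem of Kim, Marklof and Welsh \cite[Theorem~1.1]{KMW}. Our purpose is to give a simpler proof, and the larger range of $\kappa$ is a by-product. The statement is false for $\kappa=2$; see Remark~\ref{rem:sharp}.

In dimension two, Poissonian pair correlation was established by Sarnak \cite{Sar97} for almost all flat tori, and by Eskin, Margulis and Mozes \cite{EMM05} under a Diophantine condition. Results for almost all tori in higher dimension are due to VanderKam \cite{VdK} and to Blomer and Li \cite{BL}. The threshold $\kappa<2$ also appears in Hille's recent work \cite{Hille} on the sequence $yn^2$ modulo one, which uses different methods.

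\subsection{Values of quadratic forms in shrinking intervals}

Let $Q(m,m')=Q_0(m)-Q_0(m')$ and $\e(t)=\exp(2\pi\mathrm{i}t)$. For Schwartz functions $F\in\cS(\R^6)$ and $\psi\in\cS(\R)$, define
\[
\cN_{M,L}(F,\psi)=\sum_{m,m'\in\Z^3}F\Big(\frac mM,\frac{m'}M\Big)\psi\big(LQ(m,m')\big),
\qquad
J(t)=\int_{\R^6}F(v)\,\e(tQ(v))\dd v .
\]
We deduce Theorem~\ref{thm:main} from the case $L=M$ of the following formula.

\begin{thm}\label{thm:count}
Assume the hypothesis of Theorem~\ref{thm:main}, and let $0<\tau<1$. As $M\to\infty$, uniformly in $L\geq1$,
\begin{multline*}
\cN_{M,L}(F,\psi)=\frac{M^4}{L}\int_\R\psi(s)\dd s\int_\R J(t)\dd t
+M^3\psi(0)\sum_{\sigma}\int_{\R^3}F(w,\sigma w)\dd w\\
+O\Big(\frac{M^{4-\tau}}{L}\Big)+o(M^3),
\end{multline*}
where $\sigma$ runs over the eight coordinate sign changes of $\R^3$.
\end{thm}

This is \cite[Theorem~1.2]{KMW}, where $\kappa$ is close to $1$ and $\tau<1/(\kappa+1)$. For fixed $L$ the leading term is a case of the quantitative Oppenheim conjecture, proved in \cite{EMM98}; see \cite{BGHM} for error terms for general forms.

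\subsection{Escape of mass and equidistribution}

Like \cite{KMW}, we follow Marklof \cite{Mar02,Mar03} in writing $\cN_{M,L}$ as the average of a theta function along a unipotent orbit. Let $G=\SL(2,\R)$, let $\Gamma$ be the principal congruence subgroup of level $2$, and let $\mu$ be the invariant probability measure on $X=\Gamma\backslash G$. A point $z=\Gamma g$ determines the lattice $\Lambda(z)=\Z^2g$. Its \emph{height} $H(z)$ is the reciprocal of the least sup-norm of a nonzero vector in $\Lambda(z)$. Put
\[
n(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
z_M(\theta)=\Gamma\, n(2\theta)\begin{pmatrix}M^{-1}&0\\0&M\end{pmatrix},
\]
and
\[
Z_M(\xi)=\big(z_M(x_1\xi),z_M(x_2\xi),z_M(x_3\xi)\big)\in X^3,\qquad H_j(\xi)=H(z_M(x_j\xi)).
\]
Theorem~\ref{thm:count} rests on two statements about the curve $Z_M$. In both we assume the hypothesis of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:escape}
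Let $0<\beta<\frac23(1+\frac1\kappa)$ and $\delta>0$. For all $M\geq2$ and $L\geq1$,
\[
\int_{M^{-5/4}\leq|\xi|\leq L}(H_1H_2H_3)^\beta\dd\xi\ll L+M^\delta .
\]
\end{thm}

\begin{prop}\label{prop:equi}
Let $\delta>0$, $W\in L^1(\R)$ and $\varphi\in C_c(X^3)$. As $M\to\infty$, uniformly in $L\geq M^\delta$,
\[
\frac1L\int_\R W(\xi/L)\,\varphi(Z_M(\xi))\dd\xi\to\int_\R W(\xi)\dd\xi\int_{X^3}\varphi\dd\mu^3 .
\]
\end{prop}

Theorem~\ref{thm:escape} allows some $\beta>1$ because $\kappa<2$. It strengthens \cite[Theorem~1.3]{KMW}, which is the hard part of that paper. There it is proved by iterating a contraction inequality for a modified Margulis function outside an exceptional set, and this set is controlled with the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}. The counterpart of Proposition~\ref{prop:equi} is derived in \cite{KMW} from a theorem of Shah \cite{Shah}, which depends on Ratner's measure classification; see also \cite{Burrin}.

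Three observations let us do without these tools. The first is that
\begin{equation}\label{eq:pairs}
(H_1H_2H_3)^\beta=\prod_{i<j}(H_iH_j)^{\beta/2}\leq\sum_{i<j}(H_iH_j)^{3\beta/2},
\end{equation}
so a moment of order greater than $3/2$ for \emph{two} heights suffices. The divisor bound gives such a moment up to a factor $(LM)^\eps$ (Lemma~\ref{lem:moment}). The second is that this factor only matters when $L$ exceeds a power of $M$, and then two coordinates of $Z_M$ can be decoupled by Fourier series (Lemma~\ref{lem:decouple}). The third is that the same decoupling estimate supplies the nearby points needed for a direct shearing argument (Section~\ref{sec:equi}).

The individual techniques have a history. A moment bound for two heights, of order less than $1+\kappa^{-2}$, occurs as an auxiliary step in \cite[Lemmas~5.3 and~5.4]{KMW}, where its proof uses \cite{LMW}. From there we borrow the use of the divisor bound to count pairs of fractions, and the separate treatment of large and small heights. Counting nearly coincident fractions in order to integrate products of theta functions goes back to Jarn\'\i k \cite{Jar}. The Fourier argument is close in spirit to that of Marklof and Str\"ombergsson \cite{MS} for Kronecker sequences on closed horocycles. The shearing argument is Ratner's \cite{Rat}; see also \cite[Chapter~1]{Morris}. We prove all of these steps in full. Apart from textbook material, we quote only the two classical facts (A) and (B) below.

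\section{Preliminaries}

From now on $M\geq2$, $L\geq1$, $x=(x_1,x_2,x_3)$, and the hypothesis of Theorem~\ref{thm:main} is in force. Implied constants may depend on $x$, $F$, $\psi$ and on fixed exponents such as $\eps$, but not on $M$ or $L$.

\subsection{Horocycles}

The map $z_M$ has period one and parametrises a closed horocycle. We need the following facts.
\begin{itemize}
\item[(A)] (Sarnak \cite{Sar81}) For $\varphi\in C_c(X)$ we have $\int_0^1\varphi(z_M(\theta))\dd\theta\to\int_X\varphi\dd\mu$ as $M\to\infty$.
\item[(B)] (Moore \cite{Moore}; see also \cite{HM}) The flow $z\mapsto zn(t)$ on $(X,\mu)$ is mixing.
\end{itemize}
For $u\in\R^r$ write $n(u)=(n(u_1),\dots,n(u_r))\in G^r$. By (B), right translation by $n(u)$ is ergodic on $(X^r,\mu^r)$ if all $u_j$ are nonzero.

\subsection{Heights}

Minkowski's theorem gives $H\geq1$, and the sets $\{H\leq R\}$ are compact by Mahler's criterion. We have
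\[
\Lambda(z_M(\theta))=\big\{\big(q/M,\,M(2q\theta+a)\big):q,a\in\Z\big\}.
\]
Nonzero vectors with $q=0$ have norm at least $M$. So if $H(z_M(\theta))\geq R\geq1$, a shortest vector is given by integers $q,a$ with
\begin{equation}\label{eq:short}
1\leq q\leq \frac MR,\qquad |2q\theta+a|\leq\frac1{MR}.
\end{equation}
Summing over $q$, we obtain
\begin{equation}\label{eq:tail}
\big|\{\theta\in[0,1]:H(z_M(\theta))\geq R\}\big|\leq 2R^{-2}.
\end{equation}

\subsection{Theta functions}

For $\theta\in\R^3$ let
\[
S(\theta)=\sum_{m,m'\in\Z^3}F\Big(\frac mM,\frac{m'}M\Big)\,\e\Big(\sum_{j=1}^3\theta_j(m_j^2-m_j'^2)\Big).
\]

\begin{lem}\label{lem:theta}
There is a continuous function $\Theta$ on $X^3$, depending only on $F$, such that
\[
S(\theta)=M^3\,\Theta\big(z_M(\theta_1),z_M(\theta_2),z_M(\theta_3)\big),
\qquad
|\Theta(z)|\ll H(z_1)H(z_2)H(z_3).
\]
\end{lem}

\begin{proof}
Regard the Schwartz function
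\[
f(s,y)=\int_{\R^3}F\big(w+\tfrac12s,\,w-\tfrac12s\big)\,\e(w\cdot y)\dd w\qquad(s,y\in\R^3)
\]
as a function of the three planar vectors $(s_j,y_j)$, and set
\[
\Theta(\Gamma g_1,\Gamma g_2,\Gamma g_3)=\sum_{q,a\in\Z^3}(-1)^{q\cdot a}f\big((q_1,a_1)g_1,(q_2,a_2)g_2,(q_3,a_3)g_3\big).
\]
This is well defined because $\Gamma$ acts trivially on $(\Z/2\Z)^2$. The points of $\Lambda(z)$ lie on parallel lines at distance $\asymp H(z)$ from each other, with spacing $\asymp H(z)^{-1}$ on each line. Hence $O(R^2H(z))$ of them have norm at most $R$, for $R\geq1$, and $\sum_{v\in\Lambda(z)}(1+|v|)^{-3}\ll H(z)$. This gives the bound for $\Theta$. The series converges locally uniformly, so $\Theta$ is continuous.

In $S(\theta)$ write $m=w+\frac12q$ and $m'=w-\frac12q$, with $q\in\Z^3$ and $w\in\Z^3+\frac12q$. Then $m_j^2-m_j'^2=2q_jw_j$, and Poisson summation in $w$ gives the identity.
\end{proof}

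\subsection{The Diophantine condition}

The hypothesis on $x$ is used only through the next lemma.

\begin{lem}\label{lem:gap}
Let $i\neq j$ and $K,\eta>0$. The number of $(l,h)\in\Z^2$ with $0<|h|\leq K$ and $|x_il+x_jh|\leq\eta$ is $O\big(K\eta^{1/\kappa}(1+\eta)\big)$.
\end{lem}

\begin{proof}
If $(l,h)$ and $(l',h')$ satisfy the last inequality and $h\neq h'$, then
\[
|h-h'|^{-\kappa}\ll\|(h-h')x_j/x_i\|\ll\eta .
\]
So the possible values of $h$, which include $0$, are $\gg\eta^{-1/\kappa}$ apart. There are therefore $O(K\eta^{1/\kappa})$ nonzero ones in $[-K,K]$, and each admits $O(1+\eta)$ values of $l$.
\end{proof}

\section{Asymptotics of the counting function}

Here we deduce Theorems~\ref{thm:count} and~\ref{thm:main} from Theorem~\ref{thm:escape} and Proposition~\ref{prop:equi}. With $\hat\psi(\xi)=\int\psi(s)\e(-s\xi)\dd s$, Fourier inversion gives
\begin{equation}\label{eq:fourier}
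\cN_{M,L}(F,\psi)=\frac1L\int_\R\hat\psi(\xi/L)\,S(\xi x)\dd\xi,\qquad S(\xi x)=M^3\Theta(Z_M(\xi)).
\end{equation}

\subsection{Small $\xi$}

Let $|\xi|\leq M^{-5/4}$ and $F_\xi(v)=F(v)\e(M^2\xi Q(v))$. By Poisson summation, $S(\xi x)=M^6\sum_{k\in\Z^6}\hat F_\xi(Mk)$. The derivatives of $F_\xi$ of order $r$ have $L^1$-norm $O_r(M^{3r/4})$, so $\hat F_\xi(Mk)\ll_r(M^{1/4}|k|)^{-r}$ for $k\neq0$. Thus
\[
S(\xi x)=M^6J(M^2\xi)+O(1).
\]
The Fourier transform of $v\mapsto\e(tQ(v))$ has constant modulus $\asymp|t|^{-3}$, whence $J(t)\ll(1+|t|)^{-3}$. The range $|\xi|\leq M^{-5/4}$ therefore contributes to \eqref{eq:fourier} the amount
\begin{equation}\label{eq:major}
\frac{M^4}L\int_{|t|\leq M^{3/4}}\hat\psi\Big(\frac t{LM^2}\Big)J(t)\dd t+O\Big(\frac1L\Big)
=\frac{M^4}L\,\hat\psi(0)\int_\R J(t)\dd t+O\Big(\frac{M^{5/2}}L\Big).
\end{equation}

\subsection{Remaining $\xi$}

Put $\delta=1-\tau$ and fix $\beta$ with $1<\beta<\frac23(1+\frac1\kappa)$. Applying Theorem~\ref{thm:escape} with $2^kL$ in place of $L$, for $k\geq0$, and using the decay of $\hat\psi$, we find
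\begin{equation}\label{eq:weighted}
\frac1L\int_{|\xi|\geq M^{-5/4}}|\hat\psi(\xi/L)|\,(H_1H_2H_3)^\beta\dd\xi\ll1+\frac{M^\delta}L .
\end{equation}
If $L\leq M^\delta$, the remaining $\xi$ thus contribute $O(M^{4-\tau}/L)$ to \eqref{eq:fourier}. The second main term of Theorem~\ref{thm:count} obeys the same bound, so the theorem holds in this range.

Let $L\geq M^\delta$. Given $Y\geq1$, choose $\chi\in C_c(X^3)$ with $0\leq\chi\leq1$ and with $\chi=1$ wherever $H(z_1)H(z_2)H(z_3)\leq Y$. By Lemma~\ref{lem:theta},
\[
|(1-\chi)\Theta|(z)\ll Y^{1-\beta}\big(H(z_1)H(z_2)H(z_3)\big)^\beta .
\]
We apply \eqref{eq:weighted} to $(1-\chi)\Theta$ and Proposition~\ref{prop:equi} to the bounded function $\chi\Theta$. This yields
\begin{equation}\label{eq:minor}
\frac1L\int_{|\xi|\geq M^{-5/4}}\hat\psi(\xi/L)\,\Theta(Z_M(\xi))\dd\xi=\psi(0)\int\chi\Theta\dd\mu^3+O(Y^{1-\beta})+o_Y(1).
\end{equation}
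The same splitting, now with \eqref{eq:tail} and (A), gives
\begin{equation}\label{eq:torus}
M^{-3}\int_{[0,1]^3}S(\theta)\dd\theta=\int\chi\Theta\dd\mu^3+O(Y^{1-\beta})+o_Y(1),
\end{equation}
since $\beta<2$. Let $\cD$ be the set of $(m,m')\in\Z^6$ with $m_j^2=m_j'^2$ for all $j$. By orthogonality, the left side of \eqref{eq:torus} is
\begin{equation}\label{eq:diag}
M^{-3}\sum_{(m,m')\in\cD}F\Big(\frac mM,\frac{m'}M\Big)=\sum_\sigma\int_{\R^3}F(w,\sigma w)\dd w+o(1).
\end{equation}
Here we used Riemann sums, and the fact that terms with some $m_j=0$ contribute $O(M^{-1})$. Combine \eqref{eq:minor}--\eqref{eq:diag}, and let first $M$ and then $Y$ tend to infinity. Together with \eqref{eq:major}, this proves Theorem~\ref{thm:count}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Write Lebesgue measure on $\R^3$ in polar form as $\int_0^\infty\omega_\lambda\dd\lambda$, with $\omega_\lambda$ carried by the ellipsoid $Q_0=\lambda$, and put $\omega_\lambda=0$ for $\lambda\leq0$. Then $\omega_\lambda(\R_{>0}^3)=\frac32V\lambda^{1/2}$ for $\lambda>0$. For $F\in C_c^\infty(\R^6)$ we have $J(t)=\int k(s)\e(ts)\dd s$, where the function $k(s)=\int(\omega_{\lambda+s}\times\omega_\lambda)(F)\dd\lambda$ is continuous and compactly supported. By Fourier inversion,
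\[
\int_\R J(t)\dd t=k(0)=\int F\dd\Sigma,\qquad\text{where}\quad \Sigma=\int_0^\infty(\omega_\lambda\times\omega_\lambda)\dd\lambda .
\]
Theorem~\ref{thm:count} with $L=M$ and \eqref{eq:diag} now show that the positive measures
\[
P_M=M^{-3}\sum_{(m,m')\in\Z^6\setminus\cD}\delta_{(m/M,\;m'/M,\;MQ(m,m'))}
\]
converge vaguely on $\R^6\times\R$ to $\Sigma\times\mathrm{Leb}$.

Let $D(\lambda,\lambda')=V(\lambda^{3/2}-\lambda'^{3/2})/(\lambda-\lambda')$, extended continuously by $D(\lambda,\lambda)=\frac32V\lambda^{1/2}$. Let $\cB$ be the set of $(w,w',s)\in\R_{>0}^3\times\R_{>0}^3\times\R$ with
\[
Q_0(w)<2,\qquad \tfrac12\leq Q_0(w')^{3/2}<1,\qquad s\,D\big(Q_0(w),Q_0(w')\big)\in A .
\]
This set is bounded, and its boundary is null for $\Sigma\times\mathrm{Leb}$. At an atom of $P_M$, the quantity $sD$ equals $VQ_0(m)^{3/2}-VQ_0(m')^{3/2}$. Hence, for large $T=VM^3$,
\[
\frac{\cR_T(A)-\cR_{T/2}(A)}{M^3}=P_M(\cB)\to\int_{2^{-2/3}}^1\big(\tfrac32V\lambda^{1/2}\big)^2\frac{|A|}{D(\lambda,\lambda)}\dd\lambda=\frac{V|A|}2 .
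\]
So $\cR_T(A)-\cR_{T/2}(A)=\frac12|A|T+o(T)$. Summing over $T,T/2,T/4,\dots$ completes the proof.\qed

\begin{rem}\label{rem:sharp}
The theorem fails for $\kappa=2$. The obstruction is the one observed by Rudnick and Sarnak \cite{RS} for quadratic sequences; compare \cite[Section~1.1]{Hille}. Let $y=[1;a_1,a_2,\dots]$ have partial quotients $a_{k+1}=q_k$, where the $q_k$ are the denominators of its convergents. Then $q_k^2\leq q_{k+1}\leq2q_k^2$, so $y$ is $2$-Diophantine. Take $x=(1,y,1+y)$. The ratios $x_i/x_j$ lie in the $\mathrm{GL}(2,\Z)$-orbit of $y$ and are also $2$-Diophantine.

For $q=q_k$ we have $\|qy\|\leq q^{-2}$, so $\|q\lambda_j\|\leq\frac18$ whenever $\lambda_j\leq q^2/8$. Let $T=V(q/3)^3$ and $A=[V/6,V/4]$. If $T/2\leq E_i<T$ and $E_j-E_i\in A$, the mean value theorem gives $\frac13-o(1)\leq q(\lambda_j-\lambda_i)\leq2^{-2/3}+o(1)$. For large $q$ this contradicts $\|q(\lambda_j-\lambda_i)\|\leq\frac14$. Thus $\cR_T(A)=\cR_{T/2}(A)$ for arbitrarily large $T$.
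\end{rem}

\section{Escape of mass}

Throughout this section we fix $i\neq j$ and put $C_0=1/\min_k x_k$.

\subsection{Moments of two heights}

\begin{lem}\label{lem:moment}
For $0<p<1+1/\kappa$ and $\eps>0$,
\[
\int_{C_0/M\leq|\xi|\leq L}(H_iH_j)^p\dd\xi\ll L(LM)^\eps .
\]
\end{lem}

\begin{proof}
As $H\geq1$, we may assume $p>1$. For $\xi$ in the range of integration and $k\in\{i,j\}$, let $(q_k,a_k)$ give a shortest vector of $\Lambda(z_M(x_k\xi))$, as in \eqref{eq:short} with $R=1$. Since $2q_kx_k|\xi|\geq2/M$, we have
\begin{equation}\label{eq:quad}
1\leq q_k\leq M,\qquad 0<|a_k|\ll Lq_k\qquad(k=i,j).
\end{equation}
Attach to the quadruple $(q_i,a_i,q_j,a_j)$ the numbers
\[
\Delta=|x_iq_ia_j-x_jq_ja_i|,\qquad \eta=\frac{q_iq_j}{M^2}+\Delta .
\]
We have $\Delta=|x_iq_i(2q_jx_j\xi+a_j)-x_jq_j(2q_ix_i\xi+a_i)|\leq x_i+x_j$, so $\eta\ll1$.

With $\xi_k=-a_k/(2x_kq_k)$, the definition of the height gives
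\[
H_k(\xi)\ll\frac M{q_k}\big(1+M^2|\xi-\xi_k|\big)^{-1},\qquad\text{and}\qquad|\xi_i-\xi_j|\asymp\frac\Delta{q_iq_j}.
\]
For $p>1$ one has $\int_\R(1+|t|)^{-p}(1+|t-s|)^{-p}\dd t\ll(1+|s|)^{-p}$. Hence the $\xi$ belonging to a given quadruple contribute
\[
\ll M^{-2}\Big(\frac{M^2}{q_iq_j}\Big)^p\Big(1+\frac{M^2\Delta}{q_iq_j}\Big)^{-p}=M^{-2}\eta^{-p}.
\]

It remains to count the quadruples with $\eta\leq y$, where $y\ll1$. By \eqref{eq:quad}, the integers $l=q_ia_j$ and $h=-q_ja_i$ satisfy
\[
0<|l|,|h|\ll Lq_iq_j\leq LM^2y,\qquad|x_il+x_jh|\leq y .
\]
Lemma~\ref{lem:gap} allows $O(LM^2y^{1+1/\kappa})$ pairs $(l,h)$. By the divisor bound, each comes from $O((LM)^\eps)$ quadruples. So the quadruples with $y/2<\eta\leq y$ contribute $\ll L(LM)^\eps y^{1+1/\kappa-p}$, and the sum over dyadic $y\ll1$ converges.
\end{proof}

\subsection{Decoupling two coordinates}

\begin{lem}\label{lem:decouple}
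Let $\varphi:\R/\Z\to[0,1]$ be measurable, let $I\subset(0,1]$ be an interval, and let $0<\rho\leq1$. Let $U$ be the set of $\xi\in[-L,L]$ for which $\Lambda(z_M(x_j\xi))$ meets $I\times[-\rho,\rho]$. Then for $0<\eps\leq1$,
\[
\frac1L\int_U\varphi(x_i\xi)\dd\xi\ll\rho\,\frac{\#(MI\cap\Z)}M\int_0^1\varphi(\theta)\dd\theta+M^\eps L^{-1/4},
\]
with an implied constant depending only on $x$ and $\eps$.
\end{lem}

\begin{proof}
The left side is at most $2$, so we may assume $L>2C_0$. Fix an even Schwartz function $\phi\geq\mathbf 1_{[-1,1]}$ with $\hat\phi$ supported in $[-1,1]$. By Poisson summation in $a$,
\[
\Phi(\theta):=\sum_{q\in MI\cap\Z}\,\sum_{a\in\Z}\phi\Big(\frac{M(2q\theta+a)}\rho\Big)
=\frac\rho M\sum_{q\in MI\cap\Z}\,\sum_{k\in\Z}\hat\phi\Big(\frac{\rho k}M\Big)\e(2qk\theta).
\]
Thus $\Phi(\theta)=\sum_{|h|\leq K}c_h\e(h\theta)$ with $K=2M^2/\rho$. We have $c_0\ll\rho M^{-1}\#(MI\cap\Z)$, and the divisor bound gives $c_h\ll\rho M^{-1}K^{\eps/2}$ for $h\neq0$. Let $b_l$ be the Fourier coefficients of $\varphi$, so that $\sum_l|b_l|^2\leq1$. Since $\Phi\geq0$, and $\Phi(x_j\xi)\geq1$ on $U$,
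\[
\frac1L\int_U\varphi(x_i\xi)\dd\xi\leq\frac1L\int_\R\phi(\xi/L)\,\varphi(x_i\xi)\,\Phi(x_j\xi)\dd\xi
=\sum_{l,h}b_lc_h\,\hat\phi\big(L(x_il+x_jh)\big).
\]

Only pairs with $|x_il+x_jh|\leq1/L$ contribute. Among these, each of $l$ and $h$ determines the other, because $L>2C_0$. The pair $(0,0)$ gives the first term of the lemma. By Lemma~\ref{lem:gap} and $\kappa<2$, there are $O(KL^{-1/2})$ other pairs. By Cauchy--Schwarz they contribute
\[
\ll\rho M^{-1}K^{\eps/2}\big(KL^{-1/2}\big)^{1/2}\ll M^\eps L^{-1/4}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:escape}}

Let $p=3\beta/2$ and fix $p'$ with $p<p'<1+1/\kappa\leq2$. By \eqref{eq:pairs} it suffices to bound the integral of $(H_iH_j)^p$.

First let $M^{-5/4}\leq|\xi|\leq C_0/M$, and let $(q,a)$ give a shortest vector of $\Lambda(z_M(x_k\xi))$, as in \eqref{eq:short}. If $a=0$, its second coordinate has modulus $\gg M|\xi|\geq M^{-1/4}$. If $a\neq0$, then $2qx_k|\xi|\geq\frac12$, so its first coordinate is $\gg1$. In both cases $H_k\ll M^{1/4}$, and so this range contributes $O(1)$.

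We are left with $C_0/M\leq|\xi|\leq L$. If $L\leq M^{\delta/2}$, Lemma~\ref{lem:moment} with a small $\eps$ gives the bound $O(M^\delta)$. So assume $L>M^{\delta/2}$. Then we can make $(LM)^\eps$ smaller than any given positive power of $L$ by the choice of $\eps$. Put $P=L^{1/20}$. By Lemma~\ref{lem:moment} with exponent $p'$, the set where $H_iH_j>P$ contributes
\[
\ll P^{p-p'}L(LM)^\eps\ll L .
\]

For $R,R'\geq1$, apply Lemma~\ref{lem:decouple} with $\varphi$ the indicator of $\{\theta:H(z_M(\theta))\geq R\}$, with $\rho=1/R'$ and with $I=(0,1/R']$. In view of \eqref{eq:short} and \eqref{eq:tail}, this gives
\[
\big|\{\xi\in[-L,L]:H_i\geq R,\ H_j\geq R'\}\big|\ll L(RR')^{-2}+L^{4/5}.
\]
Let $R$ and $R'$ run over $1,2,4,\dots$. The set where $H_iH_j\leq P$ then contributes
\[
\ll L\sum_{R,R'}(RR')^{p-2}+L^{4/5}P^2(\log 2P)^2\ll L .
\]
This proves Theorem~\ref{thm:escape}.\qed

\section{Equidistribution}\label{sec:equi}

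\subsection{Shearing}

Let $N=n(\R)$. By a horocycle we mean a set $zN\subset X$. The next lemma is an instance of Ratner's theory of joinings \cite{Rat}, and we prove it by her method.

\begin{lem}\label{lem:shear}
Let $r\geq2$ and $u\in\R_{>0}^r$. Let $\nu$ be a probability measure on $X^r$ that is invariant under the flow $z\mapsto zn(tu)$. Suppose that
\begin{itemize}
\item[(i)] the projection of $\nu$ to any $r-1$ coordinates is $\mu^{r-1}$;
\item[(ii)] for almost every $z_1$, the conditional law of $z_2$ given $z_1$ assigns measure zero to every horocycle.
\end{itemize}
Then $\nu=\mu^r$.
\end{lem}

\begin{proof}
By Birkhoff's theorem, for $\nu$-almost every $z$ there is a measure $\nu_z$ such that
\begin{equation}\label{eq:birkhoff}
\lim_{T\to\infty}\frac1T\int_0^T\varphi(zn(tu))\dd t=\nu_z(\varphi)\qquad\text{for all }\varphi\in C_c(X^r),
\end{equation}
and $\nu=\int\nu_z\dd\nu(z)$. Since $\mu^{r-1}$ is ergodic by (B), almost every $\nu_z$ is a probability measure satisfying (i).

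Suppose $\nu\neq\mu^r$. Apply Egorov's theorem to a countable dense subset of $C_c(X^r)$. We obtain a compact set $\Omega$ with $\nu(\Omega)>0$ on which \eqref{eq:birkhoff} holds uniformly for each $\varphi$, and on which $\nu_z$ satisfies (i) and differs from $\mu^r$. As a uniform limit of continuous functions, $z\mapsto\nu_z(\varphi)$ is continuous on $\Omega$.

\smallskip\noindent\emph{Step 1: nearby points.} The intersection of $\Omega$ with some fibre $\{z_1\}\times X^{r-1}$ has positive conditional measure, and by (ii) we may assume that every $N^r$-orbit is null for this measure. Take $z\in\Omega$ in the support of its restriction to $\Omega$. Then there are
\[
g_k\in\big(\{1\}\times G^{r-1}\big)\setminus N^r\qquad\text{with}\qquad g_k\to1,\quad zg_k\in\Omega .
\]

\noindent\emph{Step 2: their divergence.} We have $zg_kn(tu)=zn(tu)\,g_k(t)$, where $g_k(t)=n(-tu)g_kn(tu)$. In each coordinate this conjugate is given by
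\begin{equation}\label{eq:conj}
n(-t)\begin{pmatrix}a&b\\c&d\end{pmatrix}n(t)=\begin{pmatrix}a-ct&b+(a-d)t-ct^2\\c&d+ct\end{pmatrix},
\end{equation}
with $tu_j$ in place of $t$. Let $a_j,b_j,c_j,d_j$ be the entries of the $j$th coordinate of $g_k$. A matrix close to the identity with $c=0$ and $a=d$ lies in $N$. So for large $k$ we can define $T_k>0$ by
\[
\max_j\,\max\big(|a_j-d_j|\,T_k,\ |c_j|\,T_k^2\big)=1 .
\]
Then $T_k\to\infty$, and therefore $c_jT_k\to0$. Pass to a subsequence along which all $(a_j-d_j)T_k$ and $c_jT_k^2$ converge. By \eqref{eq:conj},
\begin{equation}\label{eq:drift}
g_k(sT_k)\to n(p(s))\qquad\text{locally uniformly in }s,
\end{equation}
where $p:\R\to\R^r$ is a nonzero polynomial map with $p_1=0$. Fix $s>0$ with $v:=p(s)\neq0$.

\smallskip\noindent\emph{Step 3: extra invariance.} Let $\varphi\in C_c(X^r)$ and $\varphi_v(y)=\varphi(yn(v))$. Given $\eps>0$, use \eqref{eq:drift} and uniform continuity to choose $s'>s$ such that, for all large $k$,
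\[
\big|\varphi(zg_kn(tu))-\varphi_v(zn(tu))\big|\leq\eps\qquad(sT_k\leq t\leq s'T_k).
\]
Average over this interval and let $k\to\infty$. The average of the first term tends to $\nu_z(\varphi)$, by uniform convergence and continuity on $\Omega$. The average of the second tends to $\nu_z(\varphi_v)$. As $\eps$ was arbitrary, $\nu_z$ is invariant under $n(v)$.

Finally, let $B=\{j:v_j\neq0\}$. Both $B$ and its complement $B'$ are nonempty, so by (i) the projections of $\nu_z$ to $X^B$ and $X^{B'}$ are $\mu^B$ and $\mu^{B'}$. Translation by $n(v)$ is trivial on $X^{B'}$, and it is ergodic on $X^B$ by (B). For $\varphi\in C_c(X^B)$ and $\varphi'\in C_c(X^{B'})$, the mean ergodic theorem in $L^2(\mu^B)$ gives
\[
\nu_z(\varphi\otimes\varphi')=\nu_z\Big(\frac1K\sum_{k=1}^K\varphi_{kv}\otimes\varphi'\Big)\to\mu^B(\varphi)\,\mu^{B'}(\varphi')\qquad(K\to\infty).
\]
Hence $\nu_z=\mu^r$, contrary to the choice of $\Omega$.
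\end{proof}

\subsection{Proof of Proposition~\ref{prop:equi}}

Approximating $W$ in $L^1$ by step functions and rescaling $L$ (at the cost of decreasing $\delta$), we may assume that $W$ is the indicator of $[0,1]$ or of $[-1,0]$. Let $\nu_{M,L}$ be the law of $Z_M(\xi)$ for $\xi$ uniform in $[0,L]$ or $[-L,0]$, respectively. Take any sequence with $M\to\infty$ and $L\geq M^\delta$. By (A) and periodicity, the three marginals of $\nu_{M,L}$ tend to $\mu$. So the sequence is tight, and it suffices to show that every limit point $\nu$ equals $\mu^3$. Since
\[
Z_M(\xi)\,n(tx)=Z_M\Big(\xi+\frac t{2M^2}\Big),
\]
the measure $\nu$ is invariant under the flow $z\mapsto zn(tx)$.

Fix $i\neq j$, and let $\nu^{z_i}$ be the conditional law of $z_j$ given $z_i$. For an open interval $I\subset(0,1)$, let $O_I$ be the open set of $z\in X$ for which $\Lambda(z)$ meets $I\times(-1,1)$. Let $\varphi\in C_c(X)$ with $0\leq\varphi\leq1$. Apply Lemma~\ref{lem:decouple} to $\varphi\circ z_M$, with $\rho=1$ and $\eps<\delta/4$. By (A) and lower semicontinuity, in the limit we get
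\[
\int\varphi(z_i)\,\mathbf 1_{O_I}(z_j)\dd\nu\leq C\,|I|\int\varphi\dd\mu,
\]
with $C$ independent of $I$ and $\varphi$. So for almost every $z_i$,
\begin{equation}\label{eq:cond}
\nu^{z_i}(O_I)\leq C|I|\qquad\text{for all $I$ with rational endpoints.}
\end{equation}
Every unimodular lattice has a nonzero vector in $[0,1]\times[-1,1]$, and almost none has one on the boundary of this rectangle. Hence $\mu(O_{(0,1)})=1$, and so $\nu^{z_i}(O_{(0,1)})=1$ for almost every $z_i$.

Right multiplication by $N$ does not change the first coordinate of a vector. The first coordinates of all lattice vectors along one horocycle therefore form a countable set. It follows that the part of the horocycle in $O_{(0,1)}$ is covered by sets $O_I$, with rational intervals $I$ of arbitrarily small total length. By \eqref{eq:cond}, almost every $\nu^{z_i}$ assigns measure zero to every horocycle.

Lemma~\ref{lem:shear} with $r=2$ now shows that the projection of $\nu$ to any two coordinates is $\mu^2$. Both hypotheses of the lemma then hold for $\nu$ itself, with $r=3$, and so $\nu=\mu^3$.\qed

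\end{document}
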